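\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\amp}{\mathfrak a}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\DD}{\mathcal{DD}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
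\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bX}{\mathbf X}

\title[Ideal MHD near the kinetic time]{Ideal MHD on the time scale of weak Alfv\'en turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ideal incompressible magnetohydrodynamics system near a uniform
magnetic field, in a periodic box of size $L$ and dimension $n\ge2$. For
homogeneous Gaussian perturbations of amplitude $\eps\ge L^{-1/2}$, we prove that
with high probability the solution stays smooth up to time
$c\eps^{-2}(\log L)^{-4}$. This is the kinetic time of weak Alfv\'en turbulence, up
to a logarithm. For $1\ll t\ll\eps^{-2}(\log L)^{-9}$ the mean energy spectrum
moves at the rate predicted by the wave kinetic equation. On a fixed torus with a
Diophantine field, every small smooth mean-zero datum lives for a time
$c\eps^{-2}$. The proof takes the Lagrangian wave--Hodge formulation and the null
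structure of the pressure from Giardi \cite{Giardi}, and estimates the null form
by Young integration along the two Alfv\'en characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the long-time behaviour of the ideal incompressible
magnetohydrodynamic system
\begin{equation}\label{eq:mhd}\tag{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v-B\cdot\nabla B+\nabla p=0,\\
\partial_tB+v\cdot\nabla B-B\cdot\nabla v=0,\\
\Div v=\Div B=0,
\end{cases}
\end{equation}
on the torus $\T^n_L:=(\R/2\pi L\Z)^n$, with $n\ge2$ and $L\ge1$. Fix a unit vector
$e\in\R^n$. Near the equilibrium $(v,B)=(0,e)$, the Els\"asser variables
$z^\pm:=v\pm(B-e)$ satisfy
\begin{equation}\label{eq:elsasser}
\partial_tz^\pm\mp e\cdot\nabla z^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=0,
\qquad \Div z^\pm=0,\qquad z^\pm|_{t=0}=z_0^\pm .
\end{equation}
The linearised equations are solved by the Alfv\'en waves $z_0^\pm(x\pm te)$. These
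do not decay, and on a torus the two families never separate. For a perturbation
of size $\eps$, the energy method gives a solution up to time $c\eps^{-1}$.

Iroshnikov \cite{Iroshnikov} and Kraichnan \cite{Kraichnan} argued that successive
collisions of waves add up like a random walk, so that the nonlinearity needs a
time $\eps^{-2}$ to act. This is called the \emph{kinetic time}. On this scale the
energy spectrum is expected to obey a three-wave kinetic equation, derived
formally by Galtier, Nazarenko, Newell and Pouquet \cite{GNNP}, see also
\cite{NB}. The problem we address is whether \eqref{eq:mhd} has smooth solutions
for so long, and whether they transfer energy at the predicted rate. Here is a
short form of the answer. The precise statements are in \S\ref{ssec:main}.

\begin{theorem}[informal version]
Let $z_0^\pm$ be independent homogeneous Gaussian fields of amplitude $\eps$ on
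$\T^n_L$, with smooth compactly supported spectra and $L\ge\eps^{-2}$. With high
probability the solution of \eqref{eq:mhd} is smooth for
$|t|\le c\eps^{-2}(\log L)^{-4}$. For $1\ll t\ll\eps^{-2}(\log L)^{-9}$, the change in its
mean energy spectrum is given to leading order by the kinetic equation.
\end{theorem}

\textbf{Notation.} Eulerian points are denoted by $x$ and labels by $y$. We write
$(dF)_{ij}=\partial_{y^j}F^i$ and $(\nabla z)_{ij}=\partial_{x^j}z^i$. Given an exponent
$q\in[2n,\infty)$, we put
\[
\|f\|_j:=\sum_{|\gamma|\le j}\|\partial^\gamma f\|_{L^q(\T^n_L)} ,
\]
where Lebesgue measure is not normalised. Fourier coefficients $\widehat f(\xi)$, with
$\xi\in L^{-1}\Z^n$, and the inner product $\langle f,g\rangle$ are defined by
\emph{averages} over $\T^n_L$. The orthogonal projection onto $\xi^\perp$ is $P_\xi$,
and $\Pi$ is the Leray projector. The constants $c,C$ never depend on $L$, $q$, $T$
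or $\eps$. The main symbols are listed in \S\ref{sec:table}.\medskip

\textbf{Comparison with earlier work.} For smooth data, \eqref{eq:elsasser} has a
unique maximal smooth solution, and for every integer $j\ge0$
\begin{equation}\label{eq:classical}
\sum_\pm\|z^\pm(t)\|_{H^j}\le C\sum_\pm\|z_0^\pm\|_{H^j}\,
\exp\Big(C\Big|\int_0^t\sum_\pm\|\nabla z^\pm\|_{L^\infty}dt'\Big|\Big).
\end{equation}
The solution can be continued as long as the integral in \eqref{eq:classical} stays
finite, see \cite{Schmidt,CKS}. This gives the time $c\eps^{-1}$.

On $\R^n$, small \emph{localised} perturbations are global, because the two families
move apart. This goes back to Bardos--Sulem--Sulem \cite{BSS}, see also
\cite{HXY,CaiLei,WeiZhang} and the lifespan estimates of Li--Yuan \cite{LiYuan}.
That mechanism is absent for homogeneous data. On the torus, a Diophantine field is
known to be globally stable if viscosity or resistivity is present \cite{CZZ}. For
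the ideal system on a torus we know of no earlier general lifespan bound of a larger
order than $\eps^{-1}$.

The mathematical theory of wave turbulence has developed mainly for semilinear
equations. For the cubic Schr\"odinger equation, Buckmaster--Germain--Hani--Shatah
\cite{BGHS} proved the onset of the kinetic law. Collot--Germain \cite{CG} and
Deng--Hani \cite{DH1} extended it up to an arbitrarily small power of the kinetic
time, and Deng--Hani \cite{DH2} then reached the kinetic time itself. These works
sum a Duhamel series, which loses derivatives for a quasilinear system such as
\eqref{eq:elsasser}. Ma \cite{Ma} treats a derivative nonlinearity with the help of a
dissipative term. For gravity water waves, Deng--Ionescu--Pusateri \cite{DIP} obtain
long-time random solutions, on intervals that are a power of $\eps$ shorter than the
kinetic time. To our knowledge, Theorem~\ref{thm:random} is the first result that
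comes within a logarithm of the kinetic time for an inviscid quasilinear fluid
system.

Our starting point is the paper of Giardi \cite{Giardi}, which builds on work of
Zhang cited there. It studies local well-posedness at low regularity for a constant
initial field. We take three things from it. First, in Lagrangian coordinates
\eqref{eq:mhd} is a one-dimensional wave equation forced by the pressure. Second,
the source of the pressure is a null form. Third, the Hodge system for the pressure
Hessian can be inverted by a Neumann series, with no loss of derivatives. The last
fact is related to the smoothness of the Euler spray \cite{EM}.

The analytic tools also have precedents. Wave maps in $1+1$ dimensions were treated
in null coordinates by Keel--Tao \cite{KT}. They are well posed for more than half a
derivative, in Sobolev spaces \cite{MNT} and in H\"older spaces \cite{BLS}. Young
integrals \cite{Young,Gubinelli} were applied to the one-dimensional wave equation
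in \cite{QT}, and to flows of averaged vector fields in \cite{CatGub}. What we add
is a Banach-valued version of this theory under a Dini condition, and the
observation that its threshold of half a derivative, read at large scales,
is the Iroshnikov--Kraichnan time.\medskip

\textbf{The field-line modulus.} Fix an integer $k\ge1$. The cancellation of the data
along the background field is measured by
\begin{equation}\label{eq:modulus}
\varpi(h):=\max_\pm\sup_{0\le r\le h}\Big\|\int_0^rz_0^\pm(\cdot+se)\,ds\Big\|_{k+2}.
\end{equation}
For a time $T>0$ we set
\begin{equation}\label{eq:delta}
\delta=\delta(T):=\Big(T\int_0^T\frac{\varpi(h)^2}{h^2}\,dh\Big)^{1/2},
\qquad \amp:=\max_\pm\|z_0^\pm\|_{k+2}.
\end{equation}
Since $\varpi(h)\le\amp h$, we always have $\delta\le\amp T$.\medskip

\textbf{Random data and the collision operator.} Let
$A^\pm\in C_c^\infty(\R^n\setminus\{0\};\R^{n\times n})$ be even functions with
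$\xi^\top A^\pm(\xi)=0$, and let $S^\pm:=A^\pm(A^\pm)^\top$. We consider
\begin{equation}\label{eq:random}
z_0^\pm(x)=\eps L^{-n/2}\sum_{\xi\in L^{-1}\Z^n}A^\pm(\xi)\,g^\pm_\xi\,\mathrm e^{\mathrm i\xi\cdot x}.
\end{equation}
Here the $g^\pm_\xi$ are standard complex Gaussian vectors in $\mathbb C^n$, independent
except for the relation $g^\pm_{-\xi}=\overline{g^\pm_\xi}$. These fields are real and
divergence-free, and of size $\eps$ at every point of the box.

A \emph{test function} is either a real polynomial $m(\xi)$ of degree at most $2k+2$, or
a function $m(\xi)=|\xi|^2\mathrm e^{-\sigma|\xi-\xi_0|^2}$ with $\sigma>0$ and $\xi_0\in\R^n$.
We observe the spectrum through
\[
\cE_m(t):=\sum_\xi m(\xi)\,|\widehat{z^+}(t,\xi)|^2 ,
\]
which is typically of size $\eps^2$. The family $z^-$ is treated by exchanging signs.
The predicted rate of change of $\cE_m$ is $\eps^4\cK_m$, where
\begin{equation}\label{eq:collision}
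\begin{gathered}
\cK_m:=\pi\int_{\R^n}\int_{e^\perp}\kappa(\xi,\eta)\big(m(\xi+\eta)-m(\xi)\big)\,d\eta\,d\xi,\\
\kappa(\xi,\eta):=\big(\xi\cdot S^-(\eta)\xi\big)\,\tr\big(P_{\xi+\eta}S^+(\xi)\big).
\end{gathered}
\end{equation}
This is the energy part of the three-wave collision operator of \cite{GNNP}, in weak
form. The restriction $\eta\in e^\perp$ is the resonance condition.

\subsection{The main results}\label{ssec:main}

The first result is a deterministic lifespan criterion.

\begin{theorem}[lifespan criterion]\label{thm:criterion}
Let $n\ge2$ and $k\ge1$. There are constants $c,C>0$, depending only on $n$ and $k$,
with the following property. Let $L\ge1$, $2n\le q<\infty$, $T>0$, and let $z_0^\pm$ be
smooth divergence-free fields on $\T^n_L$ such that
\[
q\,\delta(T)\le c .
\]
Then the solution of \eqref{eq:elsasser} is smooth on $[-T,T]$. Moreover, if $X_t$ denotes
the flow of $v$, then
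\[
\sup_{|t|\le T}\|\nabla z^\pm(t)\|_k\le C\amp,\qquad
\sup_{|t|\le T}\|dX_t-\Id\|_k\le C\delta(T).
\]
\end{theorem}

Without cancellation, this gives back the classical time $c\amp^{-1}$. It gives much
more if $\varpi$ is bounded, or grows like the displacement of a random walk.

\begin{corollary}[Diophantine fields]\label{cor:dio}
Let $L=1$, $k\ge1$, $c_*>0$ and $\tau\ge0$. Let $z_0^\pm$ be smooth and divergence-free,
with $\|z_0^\pm\|_{H^{k+2+\tau+n/2}}\le\eps$. Assume that
$|e\cdot\xi|\ge c_*(1+|\xi|)^{-\tau}$ for all $\xi$ in the Fourier support of $z_0^\pm$. Then the
solution is smooth for $|t|\le c\eps^{-2}$ and satisfies $\|z^\pm(t)\|_{H^{k+1}}\le C\eps$ there.
The constants depend only on $n,k,c_*,\tau$.
\end{corollary}

For almost every direction $e$, the arithmetic hypothesis holds for \emph{all} mean-zero
data, with any $\tau>n-1$ and some $c_*>0$. No arithmetic condition is needed for
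random data in a large box.

\begin{theorem}[existence near the kinetic time and the kinetic law]\label{thm:random}
Fix $n\ge2$, $k\ge1$, $N\ge1$ and $A^\pm$ as above. There are $c,C>0$, depending only on
these, such that the following holds for every unit vector $e$, every
$0<\eps\le\frac12$ and every $L\ge\eps^{-2}$. Let the data be given by \eqref{eq:random}, and put
\[
T_*:=c\,\eps^{-2}(\log L)^{-4}.
\]
There is an event $\Omega$ with $\Prob(\Omega)\ge1-L^{-N}$ such that:
\begin{enumerate}
\item on $\Omega$ the solution is smooth on $[-T_*,T_*]$, and there
$\|\nabla z^\pm(t)\|_{C^{k-1}}\le C\eps\sqrt{\log L}$;
\item for every test function $m$ and all $1\le t\le T_*$,
\begin{equation}\label{eq:kinetic}
\Big|\Ex\big[\mathbf 1_\Omega\big(\cE_m(t)-\cE_m(0)\big)\big]-\eps^4t\,\cK_m\Big|
\le C_m\,\eps^4t\Big(\frac{\log 2t}{t}+\eps^2t(\log L)^9\Big),
\end{equation}
where $C_m$ depends also on $m$;
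\item $\cK_m=0$ if $m$ depends only on $e\cdot\xi$. On the other hand $\cK_{|\xi|^2}>0$,
provided that $S^+\not\equiv0$ and $S^-\not\equiv0$ on $e^\perp$.
\end{enumerate}
\end{theorem}

By (3), the spectrum spreads to higher wave numbers, and to leading order it does so
only across the field. These are the two basic predictions of weak Alfv\'en
turbulence. They also show that the exponent in $T_*$ is the natural one. If $L$ is at
most a power of $1/\eps$, then under the hypothesis in (3) the mean enstrophy has grown by
a fraction comparable to $(\log L)^{-10}$ at time $\eps^{-2}(\log L)^{-10}$.

\subsection{Overview of the proof}\label{ssec:overview}

\textbf{Unfolding the field lines.} In \cite{Giardi} the initial field is constant, so the
wave operator has constant coefficients. Here the initial field lines wander, and we
do not try to straighten them. We add the parameter $s$ along them as an independent
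variable. If $\phi_s$ is the flow of the initial field, then $X_t\circ\phi_s$ is a wave map
from the $(t,s)$ plane into the volume-preserving diffeomorphisms. In the null
coordinates $\alpha=s+t$ and $\beta=s-t$, its deformation $U$ solves an equation
\[
\partial_\alpha\partial_\beta U=\Gamma(U)(\partial_\alpha U,\partial_\beta U),
\]
where $\Gamma$ is analytic near zero on $W^{k,q}$. This equation is semilinear.\medskip

\textbf{Why the time is $\eps^{-2}$.} Each null derivative appears exactly once on the
right-hand side. Thus, in each variable separately, we only meet integrals $\int f\,dg$.
Suppose that $f$ and $g$ have increments of size $\varpi(h)$ at scale $h$. By Young's
argument, the nonlinear part of such an integral over a length $T$ is at most of order
$T\int_0^T\varpi^2h^{-2}dh=\delta^2$. For a random walk, $\varpi(h)\approx\eps\min(h,\sqrt h)$, and this
is $\eps^2T\log T$. The remaining logarithms come from the choice $q\approx\log L$, which
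makes $W^{1,q}$ norms comparable to supremum norms on the large box.\medskip

\textbf{The kinetic law.} We multiply the data by a complex number $\lambda$. The
Lagrangian solution is holomorphic for $|\lambda|<c/(q\delta)$, and so is $\cE_m(t)$ once it is
written in Lagrangian coordinates. Cauchy's estimates then bound all high-order terms
at once. Only the quartic term has to be computed, and this can be done in Eulerian
variables.

\subsection{What is left open}

We do not reach times $c\eps^{-2}$ for random data. Accordingly, \eqref{eq:kinetic} identifies
the initial rate of transfer. It does not say that the spectrum solves a closed
equation on the kinetic time scale, and such a closure has been questioned on physical
grounds \cite{SNY}. On that scale one expects a wave map with Brownian data, which has
been constructed for compact finite-dimensional targets \cite{BLS}. We also make no claim
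that singularities form after the times obtained here.

\section{Unfolding Ideal MHD into a Wave--Hodge System}\label{sec:unfold}

We first record the function-space facts that we use. For $L\ge1$, $q\ge2n$, $j\ge1$ and
$0\le i\le j$,
\begin{equation}\label{eq:calculus}
\|f\|_{L^\infty}\le C\|f\|_1,\qquad
\|fg\|_i\le C\|f\|_j\|g\|_i,\qquad
\|\nabla^2\Delta^{-1}f\|_i\le Cq\|f\|_i ,
\end{equation}
with $C=C(n,j)$. The first bound is Morrey's inequality for $W^{1,2n}$ on unit balls,
followed by H\"older's inequality. The second follows from the first and the Leibniz rule.
The third is the Calder\'on--Zygmund inequality, whose constant is $O(q)$ for $q\ge2$
\cite[Ch.~II]{Stein}, transferred to the torus \cite[Ch.~VII]{SW}. It does not depend on $L$,
by scaling. Here $\Delta^{-1}$ annihilates constants.

Let $(v,B,p)$ be a smooth solution. Let $X_t$ be the flow of $v$, and $\phi_s$ the flow of
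$B|_{t=0}$, both lifted to $\R^n$. Define
\[
\bX(t,s,y):=X_t(\phi_s(y))=:y+se+w(t,s,y).
\]
The map $\bX(t,s,\cdot)$ preserves volume, and $w$ is periodic in $y$. Put
\[
\alpha:=s+t,\qquad\beta:=s-t,\qquad U:=dw,\qquad K:=(\Id+U)^{-1},\qquad M:=K-\Id .
\]
We regard $U$ as a function of $(\alpha,\beta)$ with values in matrix fields on $\T^n_L$. In
particular $U(t,-t)=dX_t-\Id$. The initial data enter through
\begin{equation}\label{eq:free}
W^\pm(s):=\int_0^sz_0^\pm\circ\phi_r\,dr,\qquad
U_0(\alpha,\beta):=\tfrac12dW^+(\alpha)-\tfrac12dW^-(\beta).
\end{equation}
Finally, let $\mathscr R$ be the following operator on matrix fields, with summation over $l$:
\[
(\mathscr RH)_{ij}:=\partial_j\Delta^{-1}\big(\partial_i\tr H+\partial_l(H_{il}-H_{li})\big).
\]
By \eqref{eq:calculus}, its norm on $W^{k,q}$ is at most $Cq$.

The next lemma is the wave--Hodge reduction of \cite{Giardi}, in the unfolded variables.

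\begin{lemma}[unfolded wave--Hodge system]\label{lem:unfold}
We have
\begin{equation}\label{eq:gradients}
(\nabla z^+)\circ\bX=2(\partial_\alpha U)K,\qquad(\nabla z^-)\circ\bX=-2(\partial_\beta U)K .
\end{equation}
The field $G=\partial_\alpha\partial_\beta U$ satisfies
\begin{equation}\label{eq:hodge}
G+\mathscr R(GM)=\nabla^2\Delta^{-1}\tr\big((\partial_\alpha U)K(\partial_\beta U)K\big),
\end{equation}
where the spatial derivatives act on $y$. On the diagonal $\alpha=\beta$, the functions
$U,\partial_\alpha U,\partial_\beta U$ coincide with $U_0,\partial_\alpha U_0,\partial_\beta U_0$.
\end{lemma}

\begin{proof}
The induction equation gives $B(t,X_t)=dX_t\,B|_{t=0}$. Hence $\partial_s\bX=B\circ\bX$, while
$\partial_t\bX=v\circ\bX$. Since $\partial_\alpha=\frac12(\partial_s+\partial_t)$ and
$\partial_\beta=\frac12(\partial_s-\partial_t)$, we obtain
\[
\partial_\alpha w=\tfrac12z^+\circ\bX,\qquad\partial_\beta w=-\tfrac12z^-\circ\bX .
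\]
Differentiating in $y$ gives \eqref{eq:gradients}. Setting $t=0$ and using $w(0,0,\cdot)=0$ gives
the last assertion.

By the chain rule and \eqref{eq:elsasser},
\[
\partial_\beta\partial_\alpha w
=-\tfrac14\big(\partial_tz^++(z^--e)\cdot\nabla z^+\big)\circ\bX=\tfrac14(\nabla p)\circ\bX .
\]
Therefore $GK=\frac14(\nabla^2p)\circ\bX$ is symmetric. From $\Delta p=-\tr(\nabla z^+\nabla z^-)$ and
\eqref{eq:gradients}, its trace is $\tr((\partial_\alpha U)K(\partial_\beta U)K)$. So $\mathscr R(GK)$ equals
the right-hand side of \eqref{eq:hodge}. For every periodic field $F$ we have
$\mathscr R(dF)=dF$, because
$\partial_i\Div F+\partial_l(\partial_lF^i-\partial_iF^l)=\Delta F^i$. As $G$ is of this form,
$\mathscr R(GK)=G+\mathscr R(GM)$.
\end{proof}

\section{Spaces Adapted to the Field-Line Modulus}\label{sec:spaces}

Fix nonzero smooth data and $T>0$, so that $\delta>0$. Let
\[
I:=[-T,T],\qquad\mu(h):=\frac{\varpi(h)}\delta+\frac hT .
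\]

\begin{lemma}[properties of the weight]\label{lem:weight}
For $0<h\le2T$,
\begin{equation}\label{eq:weight}
\frac hT\le\mu(h)\le\min\Big(8,\frac{2\amp h}\delta\Big),\qquad
\sum_{j\ge0}2^j\mu(2^{-j-1}h)^2\le8\mu(h).
\end{equation}
\end{lemma}

\begin{proof}
The norm in \eqref{eq:modulus} is translation invariant. Hence $\varpi$ and $\mu$ are
nondecreasing and subadditive. It follows that
\begin{equation}\label{eq:dyadic}
\frac{\mu(r)^2}r\le\frac{4\mu(r/2)^2}r\le4\int_{r/2}^r\frac{\mu(h)^2}{h^2}\,dh .
\end{equation}
By \eqref{eq:delta} we have $\int_0^T\mu^2h^{-2}dh\le4/T$. Taking $r=T$ in \eqref{eq:dyadic} gives
$\mu(T)\le4$, and so $\mu(2T)\le8$. The bound $\mu(h)\le2\amp h/\delta$ follows from
$\varpi(h)\le\amp h$ and $\delta\le\amp T$. Finally, we multiply \eqref{eq:dyadic} at
$r=2^{-j-1}h$ by $h/2$ and sum over $j$. The result is at most $8h/T\le8\mu(h)$.
\end{proof}

The following is Young's dyadic argument \cite{Young,Gubinelli}. We use it three times.

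\begin{lemma}[sewing]\label{lem:sewing}
Let $\Xi(a,a')$ be elements of a Banach space, defined for $a<a'$ in a subinterval of $I$.
Assume that, with $b=(a+a')/2$,
\[
\|\Xi(a,a')-\Xi(a,b)-\Xi(b,a')\|\le H\mu(b-a)^2 .
\]
Let $\Sigma_j$ be the sum of $\Xi$ over the partition of $[a,a']$ into $2^j$ equal intervals. If
$\Sigma_j\to\Sigma$, then $\|\Sigma-\Xi(a,a')\|\le8H\mu(a'-a)$.
\end{lemma}

\begin{proof}
We have $\|\Sigma_{j+1}-\Sigma_j\|\le2^jH\mu(2^{-j-1}(a'-a))^2$. Now sum over $j$ and use \eqref{eq:weight}.
\end{proof}

For a complex Banach space $Y$, let $\cC(Y):=C^1(I;Y)$ and $\cD(Y):=C(I;Y)$, with the norms
\[
\|f\|_{\cC}:=\sup_a\|f(a)\|+\sup_{a<a'}\frac{\|f(a')-f(a)\|}{\mu(a'-a)},\qquad
\|g\|_{\cD}:=\sup_{a<a'}\frac{\big\|\int_a^{a'}g\big\|}{\mu(a'-a)} .
\]
By \eqref{eq:weight},
\begin{equation}\label{eq:equiv}
\frac\delta{2\amp}\sup\|g\|\le\|g\|_{\cD}\le T\sup\|g\|,\qquad\|f'\|_{\cD}\le\|f\|_{\cC}.
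\end{equation}
So these norms are equivalent to the usual ones, and the spaces are complete. The
purpose of the new norms is that the next estimate has an absolute constant.

\begin{proposition}[products]\label{prop:product}
Let $(f,g)\mapsto fg$ be a bilinear map $Y_1\times Y_2\to Y_3$ of norm at most $H$. Then
\[
\|fg\|_{\cC}\le H\|f\|_{\cC}\|g\|_{\cC},\qquad\|fg\|_{\cD}\le8H\|f\|_{\cC}\|g\|_{\cD}.
\]
\end{proposition}

\begin{proof}
The first bound follows by writing an increment of $fg$ as a sum of two terms. For the
second, take $\Xi(a,a')=f(a)\int_a^{a'}g$. Its dyadic sums converge to $\int_a^{a'}fg$, and
\[
\Xi(a,a')-\Xi(a,b)-\Xi(b,a')=\big(f(a)-f(b)\big)\int_b^{a'}g .
\]
Apply Lemma~\ref{lem:sewing}, and add the bound
$\|\Xi(a,a')\|\le H\sup\|f\|\,\|g\|_{\cD}\,\mu(a'-a)$.
\end{proof}

Let $E$ be the space of complex matrix fields in $W^{k,q}(\T^n_L)$. For functions of
$(\alpha,\beta)\in I^2$ we iterate the construction, with $\alpha$ as the outer variable:
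\[
\CC:=\cC(\cC(E)),\qquad\mathcal{DC}:=\cD(\cC(E)),\qquad
\mathcal{CD}:=\cC(\cD(E)),\qquad\DD:=\cD(\cD(E)).
\]
Explicitly, $\|G\|_{\DD}$ is the best constant in
\begin{equation}\label{eq:DD}
\Big\|\int_a^{a'}\!\!\int_b^{b'}G\,d\beta\,d\alpha\Big\|_k\le\|G\|_{\DD}\,\mu(|a'-a|)\,\mu(|b'-b|).
\end{equation}
The norm of $\CC$ controls four quantities: the supremum, the increments in $\alpha$ and in
$\beta$ divided by $\mu$, and the mixed increments divided by $\mu\cdot\mu$. It is at most their
sum. By \eqref{eq:equiv},
\begin{equation}\label{eq:derivs}
\begin{gathered}
\|\partial_\alpha U\|_{\mathcal{DC}}\le\|U\|_{\CC},\qquad\|\partial_\beta U\|_{\mathcal{CD}}\le\|U\|_{\CC},\\
\sup_{I^2}\big(\|\partial_\alpha U\|_k+\|\partial_\beta U\|_k\big)\le\frac{4\amp}\delta\|U\|_{\CC}.
\end{gathered}
\end{equation}

\section{Linear, Null-Form and Elliptic Estimates}\label{sec:estimates}

\subsection{The linear estimate}

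For $G\in\DD$ let
\[
(\mathcal IG)(\alpha,\beta):=\int_\beta^\alpha\!\!\int_a^\beta G(a,b)\,db\,da .
\]
Then $V=\mathcal IG$ solves $\partial_\alpha\partial_\beta V=G$, and $V,\partial_\alpha V,\partial_\beta V$ vanish
on the diagonal.

\begin{proposition}\label{prop:linear}
We have $\|\mathcal IG\|_{\CC}\le C\|G\|_{\DD}$, with an absolute constant.
\end{proposition}

\begin{proof}
Let $\|G\|_{\DD}=1$ and $V=\mathcal IG$. The mixed increments of $V$ are
\begin{equation}\label{eq:rectangle}
V(a',b')-V(a,b')-V(a',b)+V(a,b)=\int_a^{a'}\!\!\int_b^{b'}G ,
\end{equation}
and they are controlled by \eqref{eq:DD}. Let $b$ be the midpoint of $a$ and $a'$. Since
$V(b,b)=0$, identity \eqref{eq:rectangle} gives
\[
\|V(a,a')-V(a,b)-V(b,a')\|_k\le\mu(|b-a|)^2 .
\]
Moreover $V(a,a')=O(|a'-a|^2)$, so the dyadic sums of $V$ tend to zero. We apply
Lemma~\ref{lem:sewing} to $V(a,a')$ and to $V(a',a)$, and find
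\[
\|V(a,a')\|_k\le8\mu(|a'-a|)\le64\qquad\text{for all }a,a'\in I .
\]
Finally, \eqref{eq:rectangle} gives $V(a',\beta)-V(a,\beta)=V(a',a)+\int_a^{a'}\!\int_a^\beta G$. This has
norm at most $16\mu(|a'-a|)$. Increments in $\beta$ are estimated in the same way.
\end{proof}

\subsection{The pressure Hessian}

\begin{proposition}\label{prop:nonlinear}
There is $c_1=c_1(n,k)>0$ such that, for $\|U\|_{\CC}<c_1/q$, equation \eqref{eq:hodge} has a
unique solution $G=\cN(U)\in\DD$. The map $\cN$ is holomorphic on this ball, and
\begin{equation}\label{eq:nonlinear}
\|\cN(U)\|_{\DD}\le Cq\|U\|_{\CC}^2 .
\end{equation}
At each point $(\alpha,\beta)$ where $\|U\|_k<c_1/q$, equation \eqref{eq:hodge} is equivalent to
$G=\Gamma(U)(\partial_\alpha U,\partial_\beta U)$. Here $\Gamma$ is a holomorphic map from that ball of $E$
to the bounded bilinear maps on $E$.
\end{proposition}

\begin{proof}
\emph{The null form.} By \eqref{eq:calculus}, $E$ is an algebra. Apply
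Proposition~\ref{prop:product} first in $\beta$ and then in $\alpha$. It follows that
multiplication by an element of $\CC$, on either side, is bounded on each of the four
spaces, and that
\[
\|FF'\|_{\DD}\le C\|F\|_{\mathcal{DC}}\|F'\|_{\mathcal{CD}} .
\]
This is where the null structure is used: in each variable, only one factor lies in $\cD$.
The series $M=\sum_{j\ge1}(-U)^j$ converges in $\CC$, with $\|M\|_{\CC}\le C\|U\|_{\CC}$. Together
with \eqref{eq:derivs}, this gives
\[
\big\|(\partial_\alpha U)K(\partial_\beta U)K\big\|_{\DD}\le C\|U\|_{\CC}^2 .
\]

\emph{The Hodge system.} A bounded linear operator on $E$ acts on $\DD$ with the same norm.
Hence the right-hand side of \eqref{eq:hodge} has norm at most $Cq\|U\|_{\CC}^2$. Likewise, the
operator $G\mapsto\mathscr R(GM)$ has norm at most $Cq\|U\|_{\CC}\le\frac12$ on $\DD$, if $c_1$ is small.
A Neumann series now gives existence, uniqueness and \eqref{eq:nonlinear}. All the series
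converge uniformly, so $\cN$ is holomorphic. The same series, summed in $E$, define $\Gamma$.
\end{proof}

\section{The Fixed Point}\label{sec:fixed}

We now consider the data $\lambda z_0^\pm$, while $\varpi,\delta,\amp,\mu$ still refer to $z_0^\pm$. There are
two cases:
\begin{enumerate}
\item[\textbf{(R)}] $\lambda\in\R$;
\item[\textbf{(C)}] $\lambda\in\mathbb C$, and $z_0^\pm$ have Fourier support in $\{|\xi|\le R\}$.
\end{enumerate}
In case (C) the data extend to entire functions, and the constants may depend on $R$.

\subsection{The initial field lines}

Write $\phi_s(y)=y+se+w_0(s,y)$. Then \eqref{eq:free} becomes
\begin{equation}\label{eq:ode}
W^\pm(s)=\lambda\int_0^sz_0^\pm\big(\cdot+re+w_0(r)\big)\,dr,\qquad w_0=\tfrac12(W^+-W^-).
\end{equation}
In case (C) we take \eqref{eq:ode} as the definition of $w_0$ and $W^\pm$, and define $U_0$ as before.

\begin{lemma}\label{lem:lines}
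If $|\lambda|\delta$ is smaller than a suitable constant, then \eqref{eq:ode} has a solution on $I$, and
$\|U_0\|_{\CC}\le C|\lambda|\delta$. In case \textup{(C)}, the map $\lambda\mapsto U_0\in\CC$ is holomorphic.
\end{lemma}

\begin{proof}
\emph{Composition.} There is $c_0>0$ such that, for $\|w\|_{k+1},\|w'\|_{k+1}\le c_0$,
\begin{equation}\label{eq:composition}
\begin{aligned}
\|g\circ(\id+w)\|_{k+1}&\le C\|g\|_{k+1},\\
\|g\circ(\id+w)-g\circ(\id+w')\|_{k+1}&\le C\|g\|_{k+2}\|w-w'\|_{k+1}.
\end{aligned}
\end{equation}
In case (R), the map $\id+w$ is a diffeomorphism with Jacobian at least $\frac12$. The first
bound then follows by induction on the number of derivatives, from the chain rule and
\eqref{eq:calculus}. In case (C), we take $g$ with Fourier support in $\{|\xi|\le R\}$. The first bound
then follows from the expansion $g\circ(\id+w)=\sum_\gamma\partial^\gamma g\,w^\gamma/\gamma!$ and Bernstein's
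inequality $\|\partial^\gamma g\|_{k+1}\le R^{|\gamma|}\|g\|_{k+1}$. In both cases the second bound is
obtained by applying the first to $\nabla g$ along the segment from $w$ to $w'$.

In case (R), $w_0$ exists for all $s$, since $\phi_s$ is the flow of a smooth field. In case (C),
the expansion shows that \eqref{eq:ode} is an ordinary differential equation in $W^{k+1,q}$. Its
right-hand side is entire in $(\lambda,w_0)$ and bounded on bounded sets. The solution therefore
exists, and is holomorphic in $\lambda$, as long as it stays bounded.

\emph{A priori bound.} Let $J\subset I$ be a compact interval containing $0$ on which
$\|w_0\|_{k+1}\le c_0$. Let $H$ be the best constant such that
\[
\|W^\pm(a')-W^\pm(a)\|_{k+1}\le H\mu(a'-a)\qquad\text{for }a<a'\text{ in }J .
\]
It is finite, because $W^\pm$ is Lipschitz in $s$ and $\mu(h)\ge h/T$. The same bound holds for
the increments of $w_0$. Put
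\[
g_{a,a'}:=\lambda\int_a^{a'}z_0^\pm(\cdot+re)\,dr,\qquad\Xi(a,a'):=g_{a,a'}\circ(\id+w_0(a)).
\]
By \eqref{eq:modulus}, we have $\|g_{a,a'}\|_{k+2}\le|\lambda|\delta\,\mu(a'-a)$. So \eqref{eq:composition} gives
$\|\Xi(a,a')\|_{k+1}\le C|\lambda|\delta\,\mu(a'-a)$. At the midpoint $b$,
\[
\Xi(a,a')-\Xi(a,b)-\Xi(b,a')=g_{b,a'}\circ(\id+w_0(a))-g_{b,a'}\circ(\id+w_0(b)),
\]
and this has norm at most $C|\lambda|\delta H\mu(b-a)^2$. The dyadic sums of $\Xi$ converge to
$W^\pm(a')-W^\pm(a)$, since $w_0$ is Lipschitz in $s$. Lemma~\ref{lem:sewing} yields
\[
H\le C|\lambda|\delta\,(1+H).
\]
For small $|\lambda|\delta$ we conclude that $H\le2C|\lambda|\delta$, and so $\|w_0\|_{k+1}\le8H\le c_0/2$ on $J$.
By continuity, we may take $J=I$. The mixed increments of $U_0$ vanish and $W^\pm(0)=0$, so
the bound on $H$ gives $\|U_0\|_{\CC}\le C|\lambda|\delta$.
\end{proof}

\subsection{Lagrangian existence}

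\begin{proposition}\label{prop:fixed}
There is $c_2>0$ such that, if $|\lambda|q\delta<c_2$, then the equation
\begin{equation}\label{eq:fixed}
U=U_0+\mathcal I\cN(U)
\end{equation}
has a solution $U^\lambda\in\CC$ with
\begin{equation}\label{eq:bounds}
\|U^\lambda\|_{\CC}\le C|\lambda|\delta\le\frac{c_1}{4q},\qquad
\sup_{I^2}\big(\|\partial_\alpha U^\lambda\|_k+\|\partial_\beta U^\lambda\|_k\big)\le C|\lambda|\amp .
\end{equation}
In case \textup{(C)}, it depends holomorphically on $\lambda$.
\end{proposition}

\begin{proof}
Let $\rho$ be twice the bound for $\|U_0\|_{\CC}$ in Lemma~\ref{lem:lines}. For small $c_2$ we have
$\rho\le c_1/(4q)$. By Propositions \ref{prop:linear} and \ref{prop:nonlinear}, the map $\mathcal I\cN$ is
bounded by $Cq\rho^2$ on the ball of radius $2\rho$. By Cauchy's estimate, it is Lipschitz with
constant $Cq\rho$ on the ball of radius $\rho$. If $c_2$ is small, the right-hand side of
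\eqref{eq:fixed} is therefore a contraction of this ball, with constant $\frac12$. The second bound in
\eqref{eq:bounds} follows from \eqref{eq:derivs}. In case (C), the Picard iterates starting from $0$ are
holomorphic in $\lambda$ and converge uniformly.
\end{proof}

\section{Return to MHD}\label{sec:return}

\begin{lemma}\label{lem:identify}
Let $\lambda$ be real, with $|\lambda|q\delta<c_2$. Then the solution of \eqref{eq:elsasser} with data
$\lambda z_0^\pm$ is smooth on $[-T,T]$, and its deformation $U$ equals $U^\lambda$ on $I^2$.
\end{lemma}

\begin{proof}
We consider $t\ge0$, as negative times are treated in the same way. Let $[0,T^*)$ be the
maximal interval of existence. Let $t_1<T^*$, $t_1\le T$, be such that $\|U\|_k\le c_1/(2q)$ on the
part of $I^2$ where $0\le\alpha-\beta\le2t_1$. By Lemma~\ref{lem:unfold} and
Proposition~\ref{prop:nonlinear}, both $U$ and $U^\lambda$ solve
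\[
\partial_\alpha\partial_\beta U=\Gamma(U)(\partial_\alpha U,\partial_\beta U)
\]
in this region, with the same Cauchy data on the diagonal. Put $D=U-U^\lambda$, and let $\theta(t)$ be
the maximum of $\|D\|_k+\|\partial_\alpha D\|_k+\|\partial_\beta D\|_k$ on $I^2\cap\{\alpha-\beta=2t\}$. The
horizontal and vertical segments from a point of the region to the diagonal stay in the
region. Integrating along them gives $\theta(t)\le C'\int_0^t\theta$, with some finite $C'$. Hence $D=0$,
and so $\|U\|_k\le c_1/(4q)$ in the region. By continuity, $U=U^\lambda$ at all points of $I^2$ with
$0\le t<T^*$.

Now \eqref{eq:gradients}, \eqref{eq:bounds} and \eqref{eq:calculus} at $(\alpha,\beta)=(t,-t)$ give
$\|\nabla z^\pm(t)\|_{L^\infty}\le C|\lambda|\amp$ for $t<\min(T,T^*)$. By the continuation criterion
\eqref{eq:classical}, $T^*>T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
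We may assume that the data are nonzero. Take $\lambda=1$ in Lemma~\ref{lem:identify}. The bound
on $dX_t-\Id=U(t,-t)$ is contained in \eqref{eq:bounds}. Define the operators
$\mathsf E_i:=\sum_jK_{ji}\partial_{y^j}$, so that $(\partial_{x^i}f)\circ X_t=\mathsf E_i(f\circ X_t)$. By
\eqref{eq:gradients}, for $1\le l\le k+1$,
\begin{equation}\label{eq:higher}
(\partial_{i_1}\cdots\partial_{i_l}z^{+,j})\circ X_t
=2\,\mathsf E_{i_1}\cdots\mathsf E_{i_{l-1}}\big((\partial_\alpha U)K\big)_{ji_l}.
\end{equation}
By \eqref{eq:calculus}, the right-hand side has $L^q$ norm at most $C\|\partial_\alpha U\|_k\le C\amp$.
Since $X_t$ preserves volume, this proves the bound on $\nabla z^+$. The bound on $\nabla z^-$ is
proved in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dio}]
Take $q=2n$, so that $H^{k+2+n/2}\subset W^{k+2,q}$. The operator $f\mapsto\int_0^rf(\cdot+se)\,ds$ has
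symbol bounded by $\min(r,2/|e\cdot\xi|)$. Hence $\amp\le C\eps$ and $\varpi(h)\le C\eps\min(h,1)$. It follows
that $\delta(T)^2\le C\eps^2T$, and Theorem~\ref{thm:criterion} applies with $T=c\eps^{-2}$. The $L^2$ norms
of $z^\pm$ are conserved, which completes the $H^{k+1}$ bound.
\end{proof}

\section{Random Data and the Kinetic Law}\label{sec:random}

In this section the data are given by \eqref{eq:random}, and the $A^\pm$ are supported in
$\{|\xi|\le R\}$. We may assume that $N\ge4n+4$ and that the $A^\pm$ do not both vanish on the
lattice. Since $L\ge4$, we may choose
\[
\ell:=\log L,\qquad q:=2n\ell .
\]

\subsection{The lifespan}

\begin{lemma}\label{lem:event}
There is an event $\Omega$, invariant under $(z_0^+,z_0^-)\mapsto(-z_0^+,-z_0^-)$, such that
$\Prob(\Omega)\ge1-L^{-N}$ and, on $\Omega$,
\begin{equation}\label{eq:event}
\amp^2\le C\eps^2\ell,\qquad\big(q\,\delta(T)\big)^2\le C\eps^2T\ell^4\quad\text{for all }0<T\le L .
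\end{equation}
\end{lemma}

\begin{proof}
For $\vartheta\ge1/L$, the slab $\{|\xi|\le R,\ |e\cdot\xi|\le\vartheta\}$ contains at most $CL^n\vartheta$ points of
$L^{-1}\Z^n$. Let $1\le h\le L$ and $|\gamma|\le k+2$. Summing over $\vartheta=2^j/h$, $j\ge0$, we get
\[
\Ex\Big|\partial^\gamma\int_0^hz_0^\pm(x+se)\,ds\Big|^2
\le C\eps^2L^{-n}\sum_{|\xi|\le R}\min\big(h^2,|e\cdot\xi|^{-2}\big)\le C\eps^2h .
\]
Similarly, $\Ex|\partial^\gamma z_0^\pm(x)|^2\le C\eps^2$.

Let $f$ be a centred Gaussian field with $\Ex|f(x)|^2\le\varsigma^2$ for all $x$. Then
$\Ex\|f\|_{L^q}^q\le(2\pi L)^n(C\varsigma\sqrt q)^q$, and by Markov's inequality
\[
\Prob\big(\|f\|_{L^q}>H\varsigma\sqrt q\big)\le(2\pi L)^nL^{-2n\log(H/C)} .
\]
We apply this to the $O(\ell)$ fields above with $h=2^j\in[1,L]$, and to the $\partial^\gamma z_0^\pm$. Choose
$H$ large in terms of $N$, and let $\Omega$ be the event on which none of these thresholds is
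exceeded. It has the required symmetry and probability.

On $\Omega$ we have $\amp\le C\eps\sqrt\ell$. Any interval $[0,r]$ with $1\le r\le L$ splits into intervals of
distinct lengths $2^j\in[1,r]$ and one interval of length less than $1$. By translation
invariance of the norm,
\[
\varpi(h)\le C\eps\sqrt\ell\,\min(h,\sqrt h)\qquad\text{for }h\le L .
\]
Therefore $\delta(T)^2\le C\eps^2\ell\,T(1+\log L)$ for $T\le L$, which gives \eqref{eq:event}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}\textup{(1)}]
Choose $c\le1$ so small that \eqref{eq:event} gives $q\delta(T_*)\le c_2/4$, with the constant $c_2$ of
case (C). This is possible because $T_*\le\eps^{-2}\le L$. Now apply Theorem~\ref{thm:criterion}
and \eqref{eq:calculus}.
\end{proof}

\subsection{Analyticity of the spectrum}

Fix $1\le t\le T_*$, a realisation in $\Omega$, and a test function $m$. We use
\S\S\ref{sec:spaces}--\ref{sec:return} with $T=t$. Let $\cE_m(t;\lambda)$ be the value of $\cE_m(t)$ for the data
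$\lambda z_0^\pm$.

\begin{lemma}\label{lem:analytic}
The function $\lambda\mapsto\cE_m(t;\lambda)$ extends holomorphically to the disc of radius
$\Lambda:=c_2/(q\delta(t))\ge4$. Its Taylor series $\sum_{j\ge2}\lambda^j\cE_{m,j}$ satisfies
\begin{equation}\label{eq:remainder}
\Big|\cE_m(t)-\sum_{j=2}^5\cE_{m,j}\Big|\le C_m\,\eps^6t^2\ell^9 .
\end{equation}
\end{lemma}

\begin{proof}
We express $\cE_m$ through $U$ and $\partial_\alpha U$ at the point $(t,-t)$. We then substitute $U^\lambda$,
which is correct for real $\lambda$ by Lemma~\ref{lem:identify}.

For constant $m$, conservation of $\|z^+\|_{L^2}$ shows that $\cE_m(t;\lambda)=\lambda^2\cE_m(0)$. Monomials of
odd degree contribute nothing, because $z^+$ is real. Any other monomial can be written as
$\xi^{\gamma+\gamma'}$ with $1\le|\gamma|=|\gamma'|\le k+1$, and then
$\cE_m=\langle\partial^\gamma z^+,\partial^{\gamma'}z^+\rangle$. We change variables by $X_t$ and insert
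\eqref{eq:higher}, using the bilinear extension of the inner product. The result is a holomorphic
function of $(U,\partial_\alpha U)\in E\times E$ for $\|U\|_k\le c_1/q$. It is bounded by
$C\|\partial_\alpha U\|_k^2$, since the averaged $L^2$ norm is at most the $L^q$ norm.

Let now $m=|\xi|^2\mathrm e^{-\sigma|\xi-\xi_0|^2}$, and put $\mathsf F:=2(\partial_\alpha U)K$. Then $\cE_m$ is the
average over $y\in\T^n_L$ of
\[
\int_{\R^n}\chi\big(X_t(y)-X_t(y')\big)\,\mathsf F(y):\mathsf F(y')\,dy',\qquad
\chi(x):=(4\pi\sigma)^{-n/2}\mathrm e^{\mathrm i\xi_0\cdot x-x\cdot x/(4\sigma)} .
\]
Here
\[
X_t(y)-X_t(y')=\Big(\Id+\int_0^1U\big(y'+r(y-y')\big)\,dr\Big)(y-y').
\]
The right-hand side makes sense for complex $U$. We may assume that $c_1$ is so small that it
differs from $y-y'$ by at most $\frac14|y-y'|$. The kernel is then bounded by
$C_m\mathrm e^{-|y-y'|^2/(16\sigma)}$. So we again obtain a holomorphic function, bounded by
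$C_m\|\partial_\alpha U\|_k^2$.

In all cases, \eqref{eq:bounds} gives $|\cE_m(t;\lambda)|\le C_m|\lambda|^2\amp^2$ on the disc. By Cauchy's
estimates, $|\cE_{m,j}|\le C_m\amp^2\Lambda^{2-j}$. The sum over $j\ge6$ is at most $C_m\amp^2(q\delta)^4$, and
\eqref{eq:event} gives \eqref{eq:remainder}.
\end{proof}

\subsection{The quartic term}

Replacing $m$ by its even part changes neither $\cE_m$ nor $\cK_m$, so we assume that $m$ is even.
We write $m$ also for the Fourier multiplier with this symbol.

\begin{lemma}\label{lem:quartic}
We have $\cE_{m,2}=\cE_m(0)$. The coefficient $\cE_{m,4}$ is a polynomial in the data, so it is defined for all
realisations. It satisfies
\begin{gather}
\big(\Ex\,\cE_{m,4}^2\big)^{1/2}\le C_m\eps^4t^2L^{2n},\label{eq:crude}\\
\Ex\,\cE_{m,4}=\eps^4L^{-2n}\sum_{\xi,\eta}\kappa(\xi,\eta)\big(m(\xi+\eta)-m(\xi)\big)
\frac{\sin^2(t\,e\cdot\eta)}{(e\cdot\eta)^2}.\label{eq:quartic}
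\end{gather}
\end{lemma}

\begin{proof}
The profiles $f^\pm(t,x):=z^\pm(t,x\mp te)$ have the same spectra as $z^\pm$, and they solve
\[
\partial_tf^\pm=-\Pi\big(f^\mp(t,\cdot\mp2te)\cdot\nabla f^\pm\big).
\]
Fix the realisation, $L$ and $t$, and let $\lambda\to0$ through real values. By \eqref{eq:classical},
$f^\pm=O(\lambda)$ in every Sobolev space. Iterating the integral form of the equation gives
\[
f^\pm=\lambda f_1^\pm+\lambda^2f_2^\pm+\lambda^3f_3^\pm+O(\lambda^4)
\]
in every Sobolev space. With $\cL_j(r):=-\Pi\big(f_j^-(r,\cdot-2re)\cdot\nabla\big)$, the coefficients are
\[
f_1^+=z_0^+,\qquad f_2^+(t)=\int_0^t\cL_1(r)z_0^+\,dr,\qquad
f_3^+(t)=\int_0^t\big(\cL_1(r)f_2^+(r)+\cL_2(r)z_0^+\big)\,dr .
\]
By uniqueness of Taylor coefficients, $\cE_{m,2}=\cE_m(0)$ and
\[
\cE_{m,4}=\langle mf_2^+,f_2^+\rangle+2\langle mz_0^+,f_3^+\rangle .
\]
All frequencies here are at most $3R$. Hence $|\cE_{m,4}|\le C_mt^2\big(\sum_{\pm,\xi}|\widehat{z_0^\pm}(\xi)|\big)^4$,
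which gives \eqref{eq:crude}.

The field $f_2^-$ is linear in $z_0^-$. The term containing $\cL_2$ is therefore odd in $z_0^-$, and
it has mean zero by independence. Since $\cL_1(r)$ is skew-adjoint on divergence-free fields,
\begin{equation}\label{eq:two}
\begin{aligned}
\Ex\,\cE_{m,4}={}&\int_0^t\!\!\int_0^t\Ex\big\langle m\cL_1(r)z_0^+,\cL_1(r')z_0^+\big\rangle\,dr'dr\\
&-2\int_0^t\!\!\int_0^r\Ex\big\langle\cL_1(r)mz_0^+,\cL_1(r')z_0^+\big\rangle\,dr'dr .
\end{aligned}
\end{equation}
In Fourier variables,
\[
\widehat{\cL_1(r)f}(\zeta)=-\mathrm i\sum_{\xi+\eta=\zeta}\mathrm e^{-2\mathrm ir\,e\cdot\eta}
\big(\xi\cdot\widehat{z_0^-}(\eta)\big)P_\zeta\widehat f(\xi).
\]
Moreover, $\Ex\big[\widehat{z_0^\pm}(\xi)\,\widehat{z_0^\pm}(\xi')^*\big]=\eps^2L^{-n}S^\pm(\xi)\mathbf 1_{\xi=\xi'}$, and the two
families are independent. So the first expectation in \eqref{eq:two} equals
\[
\eps^4L^{-2n}\sum_{\xi,\eta}\kappa(\xi,\eta)\,m(\xi+\eta)\cos\big(2(r-r')\,e\cdot\eta\big).
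\]
The sine terms cancel under $(\xi,\eta)\mapsto(-\xi,-\eta)$. The second expectation is the same sum, with
$m(\xi)$ in place of $m(\xi+\eta)$. Finally,
$\int_0^t\int_0^t\cos(2(r-r')\vartheta)\,dr'dr=\sin^2(t\vartheta)/\vartheta^2$, and the integral over $r'<r$ is half of
this. This proves \eqref{eq:quartic}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}\textup{(2)}]
The coefficients $\cE_{m,3}$ and $\cE_{m,5}$ are bounded on $\Omega$ and odd in the data. As $\Omega$ is
symmetric, their integrals over $\Omega$ vanish. By \eqref{eq:crude}, $t\le L$ and $N\ge4n+4$, we have
$|\Ex[\mathbf 1_{\Omega^c}\cE_{m,4}]|\le C_m\eps^4$. Hence \eqref{eq:remainder} gives
\begin{equation}\label{eq:reduction}
\Big|\Ex\big[\mathbf 1_\Omega(\cE_m(t)-\cE_m(0))\big]-\Ex\,\cE_{m,4}\Big|\le C_m\big(\eps^4+\eps^6t^2\ell^9\big).
\end{equation}

It remains to evaluate \eqref{eq:quartic}. Since $S^-(\eta)\eta=0$, we can write
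\[
\kappa(\xi,\eta)=\big(\zeta\cdot S^-(\eta)\zeta\big)\tr\big(P_\zeta S^+(\xi)\big),\qquad\zeta=\xi+\eta .
\]
The first factor vanishes quadratically at $\zeta=0$. Thus
$\Phi:=\kappa\cdot(m(\xi+\eta)-m(\xi))$ is Lipschitz and compactly supported. The function
$\Psi(\vartheta):=\sin^2(t\vartheta)/\vartheta^2$ satisfies
\[
\Psi+t^{-1}|\Psi'|\le C\min(t^2,\vartheta^{-2}),\qquad\int_\R\Psi\,d\vartheta=\pi t .
\]
The majorant has integral $O(t)$. Since $t\le L$, it changes by a bounded factor when $\vartheta$ moves by
$O(1/L)$. Comparing the sum with the integral on each lattice cell, we obtain
\[
L^{-2n}\sum_{\xi,\eta}\Phi(\xi,\eta)\Psi(e\cdot\eta)
=\iint\Phi(\xi,\eta)\Psi(e\cdot\eta)\,d\eta\,d\xi+O(t^2/L).
\]
Let $\varphi(\vartheta)$ be the integral of $\Phi$ over $\{e\cdot\eta=\vartheta\}$. This function is bounded and
Lipschitz, and $\pi\varphi(0)=\cK_m$. Therefore
\[
\Big|\int_\R\varphi\Psi\,d\vartheta-t\cK_m\Big|
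\le C_m\int_\R\min(|\vartheta|,1)\min(t^2,\vartheta^{-2})\,d\vartheta\le C_m\log2t .
\]
We conclude that $|\Ex\,\cE_{m,4}-\eps^4t\cK_m|\le C_m\eps^4(\log2t+t^2/L)$. Since $1/L\le\eps^2$, this and
\eqref{eq:reduction} prove \eqref{eq:kinetic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}\textup{(3)}]
The first assertion is immediate from \eqref{eq:collision}, since $e\cdot\eta=0$ there. For the second,
write $S=S^+(\xi)$. From $S\xi=0$ we get $\tr(P_{\xi+\eta}S)=\tr S-|\xi+\eta|^{-2}\,\eta\cdot S\eta$. Hence
\[
\tr(P_{\xi+\eta}S)\big(|\xi+\eta|^2-|\xi|^2\big)
=2(\xi\cdot\eta)\tr S+\Big[\big(|\eta|^2\tr S-\eta\cdot S\eta\big)+\frac{|\xi|^2\,\eta\cdot S\eta}{|\xi+\eta|^2}\Big].
\]
The first term does not contribute to $\cK_{|\xi|^2}$, because it is odd in $\eta$ and $S^-$ is even.
Both summands in the bracket are nonnegative. They cannot vanish together if $S\ne0$ and
$\xi,\eta\ne0$. Under our hypothesis, the weight $\xi\cdot S^-(\eta)\xi$ is positive on a nonempty open
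subset of $\{S^+\ne0\}\times e^\perp$. Therefore $\cK_{|\xi|^2}>0$.
\end{proof}

\section{Table of Symbols}\label{sec:table}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\hline
\emph{symbol}&\emph{meaning}&\emph{introduced}\\\hline
$e,\ z^\pm$&background field, Els\"asser variables&\S\ref{sec:intro}\\
$\|\cdot\|_j,\ q$&norm of $W^{j,q}(\T^n_L)$ and its exponent&\S\ref{sec:intro}\\
$\varpi,\ \delta,\ \amp$&field-line modulus, small parameter, size of the data&\eqref{eq:modulus}, \eqref{eq:delta}\\
$S^\pm,\ \cE_m,\ \cK_m$&initial spectra, spectral observable, its kinetic rate&\eqref{eq:random}, \eqref{eq:collision}\\
$X_t,\ \phi_s,\ \bX$&flow of $v$, flow of the initial field, their composition&\S\ref{sec:unfold}\\
$\alpha,\ \beta$&null coordinates $s+t$ and $s-t$&\S\ref{sec:unfold}\\
$U,\ K,\ M$&deformation, $(\Id+U)^{-1}$, and $K-\Id$&\S\ref{sec:unfold}\\
$\mu,\ \cC,\ \cD$&normalised modulus and the spaces built on it&\S\ref{sec:spaces}\\
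$\mathcal I,\ \cN$&Duhamel operator and pressure nonlinearity&\S\ref{sec:estimates}\\
$\lambda$&real or complex amplitude of the data&\S\ref{sec:fixed}\\\hline
\end{tabular}
\end{center}

\end{document}
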